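\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{note}[thm]{Notation}
\newtheorem*{prob}{Problem}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\pr}{pr}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\ov}[1]{\overline{#1}}

\begin{document}

\title[Invariant cycles on Brill--Noether varieties]{Monodromy invariant cycles on Brill--Noether varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 14H51, 14C25, 14D05, Secondary: 14D07, 14H10, 14J28}


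\begin{abstract}
Let $G^r_d(C)$, $d\le g-1$, be the variety of linear series on a general curve of genus $g$.
When it is finite, Eisenbud and Harris proved in $1987$ that monodromy permutes its points transitively.
We extend their theorem to every dimension: each monodromy invariant cohomology class on $G^r_d(C)$ is a polynomial
in the theta class and the Chern classes of the tautological bundle. More precisely, the classes that are unramified
along the Gieseker--Petri divisor are exactly the tautological ones, and we give a complete set of relations among them.
It follows that the Tate conjecture holds for $G^r_d(C)\times C^n$ over the function field of the moduli space of curves,
and for a Zariski dense set of curves over number fields.
\end{abstract}

\maketitle

\section{Introduction}

We work over $\mb{C}$, except when discussing the Tate conjecture. Fix integers $g,r,d$ with
\[r\ge 1,\qquad d\le g-1,\qquad \rho:=g-(r+1)(g-d+r)\ge 0.\]
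For a smooth, projective curve $C$ of genus $g$, denote by $G^r_d(C)$ the scheme of pairs $(L,V)$, where $L$ is a line bundle of degree $d$
and $V\subset H^0(L)$ has dimension $r+1$. If $C$ is general, then $G^r_d(C)$ is smooth and projective of dimension $\rho$ by Gieseker \cite{Gi}.
It is connected for $\rho>0$ by Fulton and Lazarsfeld \cite{FL}.
It has two obvious sources of cohomology: the classes pulled back from $\Pic^d(C)$, among them the theta class $\theta$, and the Chern classes
$c_1,\dots,c_{r+1}$ of the bundle with fiber $V^\vee$. They generate the \emph{tautological ring}
\[R^*\subset H^*(G^r_d(C),\mb{Q}).\]
Outside the middle degree, the cohomology is governed by a Lefschetz theorem (see Debarre \cite{De} and Felisetti and Fontanari \cite{FF}).
The Euler characteristic was computed by Parusi\'nski and Pragacz \cite{PP}.
The middle cohomology is strictly larger than $R^\rho$, and much less is known about it.

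Let $\mc{M}_g^\circ\subset\mc{M}_g$ be the open substack over which $G^r_d(C)$ is smooth of dimension $\rho$.
Its complement is the \emph{Gieseker--Petri locus}. The group $\Pi_g:=\pi_1(\mc{M}^\circ_g)$ acts on the cohomology of $G^r_d(C)$ and surjects onto the
mapping class group $\Mod_g$. The kernel $N_g$ of this surjection is normally generated by small loops around the divisorial components of the Gieseker--Petri locus.
Every cycle on the universal variety of linear series restricts to a $\Pi_g$-invariant class. This leads to the following cohomological Franchetta problem.

\begin{prob}
Determine the ring of $\Pi_g$-invariant classes in $H^*(G^r_d(C),\mb{Q})$. Are all of them algebraic?
\end{prob}

In the excluded case $r=0$, the variety is a symmetric product and the answer is contained in the work of Macdonald \cite{Mac}.
For $\rho=0$, the problem asks whether monodromy is transitive on a finite set. This is the theorem of Eisenbud and Harris \cite{EH},
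which was sharpened by Bercov and Proctor \cite{BP} and by Edidin \cite{Ed}.
For $\rho=r=1$, Ciliberto, Harris and Teixidor i Bigas \cite{CHT} studied the endomorphisms of the Jacobian of $G^1_d(C)$.
A related Franchetta problem for line bundles was treated by Ciliberto \cite{Ci}.
We know of no result in the literature on the invariant part of the middle cohomology in arbitrary dimension.
The theory of Lefschetz pencils is not available here: the varieties $G^r_d(C)$ do not form a linear system, and their singularities
along the Gieseker--Petri locus are poorly understood. Our main result is the following.

\begin{thm}[see Theorem \ref{th:main} and Corollary \ref{cor:inv}]\label{th:intro1}
A class in $H^*(G^r_d(C),\mb{Q})$ is fixed by $N_g$ if and only if it lies in $R^*$.
The ring of $\Pi_g$-invariant classes is generated by $\theta,c_1,\dots,c_{r+1}$.
\end{thm}

The relations have the same shape as Mumford's relations for rank $2$ bundles, in the form given by King and Newstead \cite{KN}.
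Denote by $\Lambda^k_0\subset H^k(\Pic^d(C),\mb{Q})$ the primitive part with respect to $\theta$.
To each partition $\kappa$ with at most $r+1$ parts we attach an explicit polynomial $B_\kappa(\theta,c_1,\dots,c_{r+1})$ of degree $|\kappa|$,
built from Bessel polynomials (see \eqref{eq:B}).

\begin{thm}[see Theorem \ref{th:rel}]\label{th:intro2}
Let $I_n$ be the span of the polynomials $\theta^lB_\kappa$ with $l+2|\kappa|>n$. Then $I_n$ is an ideal and
\[R^*\cong\bigoplus_{k=0}^{\rho}\Lambda^k_0\otimes\frac{\mb{Q}[\theta,c_1,\dots,c_{r+1}]}{I_{\rho-k}}.\]
In particular, the ring of $\Pi_g$-invariant classes is $\mb{Q}[\theta,c_1,\dots,c_{r+1}]/I_\rho$.
\end{thm}

Let $X$ be smooth and projective over a finitely generated field $K$. The \emph{Tate conjecture for $X$ over $K$} \cite{Ta} asserts that, for every $i$,
the Galois invariants of $H^{2i}(X_{\ov K},\mb{Q}_\ell(i))$ are spanned by classes of cycles on $X$.

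\begin{thm}[see Theorem \ref{th:tate}]\label{th:intro3}
Fix a prime $\ell$. The Tate conjecture holds for $G^r_d(C)\times C^n$, for all $n\ge0$, when $C$ is the generic curve of genus $g$ over $\mb{Q}(\mc{M}_g)$.
It also holds, over their residue fields, for the curves in a Zariski dense set of closed points of $\mc{M}_{g,\mb{Q}}$.
\end{thm}

The first assertion remains true on every finite \'etale cover of $\mc{M}_g$. We make no claim about covers that ramify along the Gieseker--Petri divisor.
On such covers new invariant classes do appear, already for $\rho=0$. In particular, we do not prove the Hodge conjecture for $G^r_d(C)$ with $C$ very general.

The proof of Theorem \ref{th:intro1} has two parts. In the first, we let $C$ vary only in a linear system on a K3 surface, as in Lazarsfeld's proof of the
Gieseker--Petri theorem \cite{La}. By work of Markman \cite{Ma1}, the total space of the family of varieties $G^r_d(C)$ is then stratified by
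open subsets of flag bundles over moduli spaces of sheaves. Generators for the cohomology of these moduli spaces are known \cite{Ma2},
and the global invariant cycle theorem shows that $\Pi_g$-invariant classes are tautological.
Stratifications of a total space are used in a similar way by Fu, Laterveer and Vial \cite{FLV} for Franchetta problems in Chow groups.

In the second part we pass from $\Pi_g$ to $N_g$, by degenerating $C$ to an irreducible curve with one node and normalization $C'$.
The limit of $G^r_d(C)$ has normal crossings along $G^r_{d-1}(C')$, which has dimension $\rho-1$.
The vanishing cycle map sends $N_g$-invariant classes to $N_{g-1}$-invariant classes. By induction on $\rho$, the Dehn twist therefore fixes
the non-tautological part of any $N_g$-invariant class, and the first part applies.
An induction from $(g-1,d-1)$ to $(g,d)$, by means of elliptic tails, was used by Farkas \cite{Fa} to construct Gieseker--Petri divisors.

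{\bf Outline:} In \S\ref{sec2}, we define the tautological ring and split it off from the cohomology.
In \S\ref{sec3}, we find its relations. In \S\ref{sec4}, we treat curves on a K3 surface.
In \S\ref{sec5}, we study the nodal degeneration. In \S\ref{sec6}, we prove Theorems \ref{th:intro1} and \ref{th:intro3}.

{\bf Notation:} Cohomology has rational coefficients unless others are shown.
Fundamental groups of stacks are orbifold fundamental groups. Grassmannians and projective bundles parameterize subspaces.

\section{Preliminaries: Tautological classes}\label{sec2}

We refer to \cite[Chapters IV and VII]{ACGH} for the basic theory of the varieties $G^r_d(C)$.

\begin{note}\label{note}
Set $m:=r+1$ and $s:=g-d+r$. Then $2\le m\le s$ and $g=ms+\rho\ge4$.
Let $C$ be a curve in $\mc{M}^\circ_g$. Write $J:=\Pic^d(C)$ and $G:=G^r_d(C)$, and let $u:G\to J$ be the projection.
Choose a Poincar\'e bundle $\mc{L}$ on $C\times J$ that is trivial on $\{x\}\times J$ for some $x\in C$.
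Choose a reduced divisor $D$ on $C$ of large degree $f$, and consider the evaluation map
\[\sigma:E:=\pr_{J*}\mc{L}(D)\longrightarrow F:=\pr_{J*}(\mc{L}(D)|_D).\]
The ranks $e$ and $f$ of $E$ and $F$ satisfy $f-e=g-1-d\ge0$. In cohomology, $c(E)=\exp(-\theta)$ and $c(F)=1$.
The bundle $\Hom(E,F)$ is ample \cite{FL}.

Let $\mc{V}$ be the tautological subbundle on $\mb{G}:=\Gr(m,E)$. Then $G\subset\mb{G}$ is the zero scheme of $\sigma|_{\mc{V}}$.
This section vanishes transversally at $(L,V)$ if and only if the Petri map $V\otimes H^0(K_C\otimes L^{-1})\to H^0(K_C)$ is injective.
The classes $c_i:=c_i(\mc{V}^\vee)\in H^{2i}(G)$ do not depend on $x$ or $D$, and they are $\Pi_g$-invariant.
The tautological ring $R^*$ is the image of $H^*(\mb{G})\to H^*(G)$.
\end{note}

\subsection{The Lefschetz theorem}
The following statement is of the type proved in \cite{De,FF}. We give a short proof, since a variant of it is needed in \S\ref{sec5}.

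\begin{prop}\label{prop:lef}
The restriction $H^i(\mb{G})\to H^i(G)$ is bijective for $i<\rho$ and injective for $i=\rho$.
\end{prop}

\begin{proof}
Consider the varieties
\[\mc{A}:=\{(L,\varphi)\mid \varphi\in\Hom(F_L,E_L),\ \mathrm{tr}(\sigma\varphi)=1\},\qquad
\mc{Y}:=\{(L,V,\varphi)\in\mb{G}\times_J\mc{A}\mid \mathrm{Im}\,\varphi\subset V\}.\]
The variety $\mc{A}$ is the complement of an ample divisor in $\mb{P}(\Hom(E,F)^\vee)$, so it is affine.
The projection $\mc{Y}\to\mb{G}\setminus G$ is a bundle of affine spaces of dimension $mf-1$.

The projection $\pi:\mc{Y}\to\mc{A}$ is proper. Its fiber over a map $\varphi$ of rank $k\le m$ has dimension $(m-k)(e-m)$.
The locus in $\mc{Y}$ where $\varphi$ has rank $k$ has codimension $(m-k)(f-k)$, which is at least as large because $f\ge e$.
Thus $\pi$ is semismall and $R\pi_*\mb{Q}[\dim\mc{Y}]$ is perverse.
By Artin vanishing \cite[\S4.1]{BBD}, $H^i_c(\mc{Y})=0$ for $i<\dim\mc{Y}=\dim\mb{G}+mf-1$. Hence
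\[H^i_c(\mb{G}\setminus G)\cong H_c^{i+2mf-2}(\mc{Y})=0\quad\mbox{for } i\le\dim\mb{G}-mf=\rho.\]
The long exact sequence of the pair $(\mb{G},G)$ finishes the proof.
\end{proof}

\subsection{The non-tautological part}
Denote by $P\subset H^*(G)$ the orthogonal complement of $R^*$ for the intersection pairing.

\begin{cor}\label{cor:split}
The intersection pairing is non-degenerate on $R^*$. There is a $\Pi_g$-stable decomposition $H^*(G)=R^*\oplus P$, and $P\subset H^\rho(G)$.
\end{cor}

\begin{proof}
Let $\omega\in R^2$ be the restriction of an ample class on $\mb{G}$.
By Proposition \ref{prop:lef} and the hard Lefschetz theorem, $R^i=H^i(G)$ for $i\ne\rho$.
The sub-Hodge structure $R^\rho$ contains $\omega H^{\rho-2}(G)$. It is therefore the orthogonal sum of $\omega H^{\rho-2}(G)$ and a
sub-Hodge structure of the primitive cohomology. The pairing is non-degenerate on both summands by the Hodge--Riemann relations.
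Finally, $R^*$ and the pairing are preserved by $\Pi_g$.
\end{proof}

\section{A complete set of relations}\label{sec3}

In this section we prove Theorem \ref{th:rel}, keeping Notation \ref{note}.
By Corollary \ref{cor:split}, a tautological class vanishes exactly when it pairs to zero with all tautological classes.
So it suffices to diagonalize the intersection numbers.

\subsection{Intersection numbers}
Let $x_1,\dots,x_m$ be the Chern roots of $\mc{V}^\vee$. Set $A:=\mb{Q}[\theta,c_1,\dots,c_m]$, graded by $\deg\theta=1$ and $\deg c_i=i$.
All partitions below have at most $m$ parts, and $s_\kappa\in A$ is the Schur polynomial in the $x_i$.
Define a linear form $\Psi:A\to\mb{Q}$ by
\[\Psi(\theta^ls_\kappa):=\det\left(\frac{1}{(s+\kappa_i-i+j)!}\right)_{1\le i,j\le m}.\]
The class of $G$ in $\mb{G}$ is $(x_1\cdots x_m)^f$, and $c_k(-E)=\theta^k/k!$.
The Gysin formula for a Grassmann bundle then gives the classical identity (see \cite{HT})
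\begin{equation}\label{eq:push}
u_*(s_\kappa)=\Psi(s_\kappa)\,\theta^{ms+|\kappa|}.
\end{equation}

\subsection{Bessel polynomials}
Set $a:=g-d\ge1$, so that $s=a+m-1$. Define
\begin{equation}\label{eq:B}
b_n(x):=\sum_{k=0}^n(-1)^{n-k}\binom nk\frac{(a+n+k-1)!}{(a+2n-1)!}\,x^k\theta^{n-k},\qquad
B_\kappa:=\frac{\det\big(b_{\kappa_i+m-i}(x_j)\big)}{\prod_{i<j}(x_i-x_j)}.
\end{equation}
Up to scaling, the $b_n$ are the generalized Bessel polynomials of Krall and Frink \cite{KF}. See \cite{Ha} for their analogues in several variables.
The polynomial $B_\kappa\in A$ is homogeneous of degree $|\kappa|$ and congruent to $s_\kappa$ modulo $\theta$.
Hence the products $\theta^lB_\kappa$ form a basis of $A$.

\begin{lem}\label{lem:orth}
We have $\Psi(B_\kappa B_\nu)\ne0$ if and only if $\kappa=\nu$.
\end{lem}

\begin{proof}
The form $\Psi$ is unchanged by multiplication by $\theta$, so we may set $\theta=1$.
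Let $\psi$ be the linear form on $\mb{Q}[x]$ with $\psi(x^k)=1/(a+k)!$. Then $\psi(x^jb_n)$ is a non-zero multiple of
\[\sum_{k=0}^n(-1)^k\binom nk\frac{(a+n+k-1)!}{(a+j+k)!}.\]
For $j<n$ the fraction is a polynomial in $k$ of degree less than $n$, so the sum vanishes.
For $j=n$ the sum equals $\int_0^1t^{a+n-1}(1-t)^n\,dt>0$. Thus $\psi(b_jb_n)\ne0$ if and only if $j=n$.

For polynomials $p_1,\dots,p_m,q_1,\dots,q_m$ in one variable, expanding the determinants gives
\[\frac1{m!}\,\psi^{\otimes m}\big(\det(p_i(x_j))\det(q_i(x_j))\big)=\det\big(\psi(p_iq_j)\big).\]
Take $p_i=x^{\kappa_i+m-i}$ and $q_j=x^{j-1}$. This shows that, for every symmetric polynomial $h$,
\[\Psi(h)=\frac{(-1)^{m(m-1)/2}}{m!}\,\psi^{\otimes m}\Big(h\prod_{i<j}(x_i-x_j)^2\Big).\]
Using the same identity again, we get $\Psi(B_\kappa B_\nu)=\pm\det\big(\psi(b_{\kappa_i+m-i}\,b_{\nu_j+m-j})\big)$.
This matrix is diagonal and invertible if $\kappa=\nu$, and it has a zero row otherwise.
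\end{proof}

\begin{thm}\label{th:rel}
The span $I_n\subset A$ of the $\theta^lB_\kappa$ with $l+2|\kappa|>n$ is an ideal, and the natural map
$\bigoplus_{k=0}^{\rho}\Lambda^k_0\otimes A/I_{\rho-k}\to R^*$ is an isomorphism.
\end{thm}

\begin{proof}
The degree $j$ part $A_j$ has basis $\theta^{j-|\kappa|}B_\kappa$ with $|\kappa|\le j$.
By Lemma \ref{lem:orth}, the space $\{h\in A_j\mid\Psi(hA_{n-j})=0\}$ is spanned by the basis elements with $|\kappa|>n-j$.
It is therefore the degree $j$ part of $I_n$. This description shows that $I_n$ is an ideal, equal to $A$ if $n<0$.

By the Lefschetz decomposition on $J$, the map $\bigoplus_{k=0}^g\Lambda_0^k\otimes A\to R^*$ is onto.
By Corollary \ref{cor:split}, its kernel is the radical of the induced pairing.
Let $w\in\Lambda^k_0$ and $w'\in\Lambda^{k'}_0$, and let $h,h'\in A$ be homogeneous. By \eqref{eq:push},
\[\int_Gww'hh'=\Psi(hh')\int_Jww'\,\theta^{ms+\deg(hh')}.\]
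The last integral vanishes unless $k=k'$ and $\deg(hh')=\rho-k$. In that case it is a perfect pairing on $\Lambda^k_0$.
So the radical is $\bigoplus_k\Lambda_0^k\otimes I_{\rho-k}$, as required.
\end{proof}

\begin{rem}
The first polynomial is $B_{(1)}=c_1-\frac{m}{m+s}\theta$. When $\rho=1$, the theorem gives $(m+s)c_1=m\theta$ on the curve $G$.
\end{rem}

\section{Invariant classes for curves on a K3 surface}\label{sec4}

Our goal in this section is to show that $\Pi_g$-invariant classes are tautological (Theorem \ref{th:k3}).

\begin{note}
Let $S$ be a K3 surface with $\Pic(S)=\mb{Z}H$, where $H$ is ample and $H^2=2g-2$.
Let $B\subset|H|$ be the open set of smooth curves $C$ for which $H^0(L)\otimes H^0(K_C\otimes L^{-1})\to H^0(K_C)$ is injective for all $L$ of degree $d$.
It is non-empty by \cite{La}. Denote by $\mf{P}\to B$ the stack of pairs $(C,L)$ with $\deg L=d$.
For $n\ge m$, denote by $\mf{G}_n$ the stack of tuples
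\[(C,L,V,V'),\qquad V\subset V'\subset H^0(L),\qquad \dim V=m,\quad\dim V'=n.\]
It is smooth over $B$ and carries tautological bundles $\mc{V}\subset\mc{V}'$.
Set $\mf{G}:=\mf{G}_m$, and let $\pi_n:\mf{G}_n\to\mf{G}$ be the projective morphism that forgets $V'$.
\end{note}

We use stacks only in order to have universal sheaves. They are all smooth quotients of varieties by general linear groups.
Their cohomology in any bounded range of degrees is thus that of a smooth variety approximating the Borel construction.

\subsection{Classes of lowest weight}
For such a stack $X$, consider the subring $W(X):=\bigoplus_kW_kH^k(X)$ of $H^*(X)$.
It contains all Chern classes, and it is preserved by pull-back and by proper push-forward.
The following properties are standard \cite{Del,PS}.
\begin{enumerate}
\item[(W1)] If $U\subset X$ is open, then $W(X)\to W(U)$ is onto. If $Z=X\setminus U$ is smooth, then the kernel is the image of $W(Z)$ under the Gysin map.
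\item[(W2)] If $Y\to X$ is the Grassmann bundle of a vector bundle, then $W(Y)$ is generated over $W(X)$ by the Chern classes of the tautological subbundle.
\end{enumerate}

\subsection{Moduli of sheaves}
Let $\mf{M}_n$ be the stack of stable sheaves on $S$ with Mukai vector $(n,H,g-1-d+n)$.
If non-empty, it is a $\mb{C}^*$-gerbe over a smooth, projective variety $M_n$.
Sending $(C,L)$ to the sheaf $K_C\otimes L^{-1}$ on $S$ identifies $\mf{P}$ with an open substack of $\mf{M}_0$.
Denote by $\mc{F}$ the resulting sheaf on $S\times\mf{P}$. We need two theorems of Markman.

\begin{thm}[Markman]\label{th:mar}
Let $n\ge1$.
\begin{enumerate}
\item (\cite[\S1 and \S5]{Ma1}, see also \cite{Yo}.) For $Q\in\mf{M}_0$ with $h^1(Q)=n$, the universal extension
\[0\to H^1(Q)\otimes\mc{O}_S\to\widetilde{Q}\to Q\to0\]
defines a point $\widetilde Q\in\mf{M}_n$ with $h^1(\widetilde Q)=0$. In this way the locus $\{h^1=n\}\subset\mf{M}_0$ becomes the
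Grassmann bundle with fiber $\Gr(n,H^0(\widetilde Q))$ over the open substack $\{h^1=0\}\subset\mf{M}_n$.
\item (\cite[Corollary 2 and \S3]{Ma2}.) The ring $H^*(\mf{M}_n)$ is generated by the K\"unneth components of $\ch(\mc{E})$,
where $\mc{E}$ is the universal sheaf on $S\times\mf{M}_n$.
\end{enumerate}
\end{thm}

Both statements are proved there for the varieties $M_n$. The first passes to stacks because the construction respects scalar automorphisms.
For the second, note that $H^*(\mf{M}_n)=H^*(M_n)[\zeta]$, where $\zeta$ is the first Chern class of $\pr_*(\mc{E}\otimes H^k)$, for large $k$, divided by its rank.
By Grothendieck--Riemann--Roch, $\zeta$ is a combination of K\"unneth components of $\ch(\mc{E})$.
Markman's generators of $H^*(M_n)$ pull back to the K\"unneth components of $\ch(\mc{E})\exp(-\zeta)$.

Denote by $T_n\subset W(\mf{G}_n)$ the subring generated by $W(\mf{P})$ and the Chern classes of $\mc{V}$ and $\mc{V}'$.

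\begin{prop}\label{prop:gen}
We have $W(\mf{G})=\sum_{n\ge m}\pi_{n*}T_n$.
\end{prop}

\begin{proof}
Let $\mf{Z}_n\subset\mf{G}_n$ be the open substack where $V'=H^0(L)$. We first show that $T_n\to W(\mf{Z}_n)$ is onto.
We have $H^1(K_C\otimes L^{-1})=H^0(L)^\vee$. By Theorem \ref{th:mar}(1), the locus $\{h^0(L)=n\}\subset\mf{P}$ is therefore open in a Grassmann bundle
over an open substack of $\mf{M}_n$, with tautological subbundle $\mc{V}'^\vee$.
The stack $\mf{Z}_n$ is the Grassmann bundle $\Gr(m,\mc{V}')$ over this locus.
By (W1), (W2) and Theorem \ref{th:mar}(2), $W(\mf{Z}_n)$ is generated by the Chern classes of $\mc{V}$ and $\mc{V}'$ and the K\"unneth components of
\[\ch(\mc{E})=\ch(\mc{V}'^\vee)+\ch(\mc{F}).\]
The K\"unneth components of $\ch(\mc{F})$ lie in $W(\mf{P})$, so all these generators come from $T_n$.

Now let $\mf{U}_n\subset\mf{G}$ be the open substack where $h^0(L)\le n$.
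Over $\mf{U}_n$, the morphism $\pi_n$ is a closed immersion of the smooth stack $\mf{Z}_n$, with complement $\mf{U}_{n-1}$. By (W1), the sequence
\[W(\mf{Z}_n)\xrightarrow{\pi_{n*}}W(\mf{U}_n)\to W(\mf{U}_{n-1})\to0\]
is exact. Since $\mf{U}_{m-1}$ is empty, induction shows that $\sum_{j\le n}\pi_{j*}T_j$ surjects onto $W(\mf{U}_n)$.
For large $n$ we have $\mf{U}_n=\mf{G}$, and the proposition follows.
\end{proof}

\begin{thm}\label{th:k3}
For $C\in B$, every $\pi_1(B)$-invariant class in $H^*(G)$ lies in $R^*$. In particular, $P$ contains no non-zero $\Pi_g$-invariant class.
\end{thm}

\begin{proof}
Let $\mc{G}_B\to B$ be the smooth, projective family of the varieties $G^r_d(C)$.
By the global invariant cycle theorem \cite[Th\'eor\`eme 4.1.1]{Del}, an invariant class is the restriction of a class in $W(\mc{G}_B)$.
The Poincar\'e bundle $\mc{L}$ factors the inclusion of the fiber as $G\to\mf{G}\to\mc{G}_B$.
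By Proposition \ref{prop:gen}, it suffices to show that $\pi_{n*}t$ pulls back into $R^*$ for every $t\in T_n$.

Set $G_n:=G\times_{\mf{G}}\mf{G}_n$. Both $\mf{G}$ and $\mf{G}_n$ are smooth over $B$, so the pull-back of $\pi_{n*}t$ to $G$ is the push-forward of $t|_{G_n}$.
The class $t|_{G_n}$ is a polynomial in classes from $J$ and Chern classes of $\mc{V}$ and $\mc{V}'$.
By the choice of $B$, the variety $G_n$ is the transversal zero locus of a section of $\Hom(\mc{V}'/\mc{V},F)$ on the Grassmann bundle $\Gr(n-m,E/\mc{V})\to G$.
Thus our class is the push-forward, along this bundle, of a polynomial in the Chern classes of $\mc{V}'/\mc{V}$ with coefficients in $R^*$.
Such a push-forward is a polynomial in the Chern classes of $E/\mc{V}$ with coefficients in $R^*$, and so it lies in $R^*$.

The last assertion holds because $B$ maps to the connected stack $\mc{M}_g^\circ$.
\end{proof}

\section{Degeneration to a nodal curve}\label{sec5}

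For a two-pointed curve $(C',p,q)$ of genus $g-1$, denote by $C_0$ the nodal curve obtained by identifying $p$ with $q$, and by $\nu:C'\to C_0$ its normalization.
Set $J':=\Pic^{d-1}(C')$ and $G':=G^r_{d-1}(C')$, with projection $u':G'\to J'$.
The triple $(g-1,r,d-1)$ has the same $m$ and $s$ as $(g,r,d)$, and its Brill--Noether number is $\rho-1$.
For general $C'$ we write $H^*(G')=R'^*\oplus P'$, as in Corollary \ref{cor:split}. If $\rho=0$, then $G'$ is empty.

\subsection{The Petri map on a nodal curve}
We use the pointed Gieseker--Petri theorem (see \cite{CHT} and \cite[Theorem 1.1]{COP}).
It says that on a general pointed curve $(C',p)$, the linear series with a given vanishing sequence at $p$ form a smooth scheme of the expected dimension.
In terms of conormal spaces, this means the following. Let $L$ be a line bundle, and let $v_0,\dots,v_n$ be a basis of $H^0(L)$
vanishing at $p$ to orders $a_0<\dots<a_n$. Then the multiplication map
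\begin{equation}\label{eq:petri}
\bigoplus_i v_i\otimes H^0(K_{C'}\otimes L^{-1}(a_ip))\longrightarrow H^0(K_{C'})
\end{equation}
is injective.

\begin{lem}\label{lem:petri}
There is a dense open substack $\mc{U}\subset\mc{M}_{g-1,2}$ over which the following hold:
\begin{enumerate}
\item $G'$ is smooth of dimension $\rho-1$, or is empty if $\rho=0$;
\item $H^0(L_0)\otimes H^0(\omega_{C_0}\otimes L_0^{-1})\to H^0(\omega_{C_0})$ is injective for every line bundle $L_0$ of degree $d$ on $C_0$.
\end{enumerate}
\end{lem}

\begin{proof}
The first condition is the Gieseker--Petri theorem. For the second, put $L=\nu^*L_0$. The map in question is a restriction of
\[\mu:H^0(L)\otimes H^0(K_{C'}\otimes L^{-1}(p+q))\to H^0(K_{C'}(p+q)).\]
As $L$ varies in degree $d$, the lines in $\ker\mu$ form a scheme that is proper over the space of triples $(C',p,q)$, where we now allow $p=q$.
So it suffices to prove that $\mu$ is injective for all $L$ when $(C',p)$ is general and $q=p$.

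Suppose that $\sum v_iw_i=0$ with $w_i\in H^0(K_{C'}\otimes L^{-1}(2p))$.
If $(a_0,a_1)=(0,1)$, then by Riemann--Roch no $w_i$ has a pole at $p$.
Otherwise $a_i\ge2$ for $i\ge1$. Then $v_iw_i$ is regular at $p$ for $i\ge1$, and hence also for $i=0$.
In both cases each $w_i$ has a pole of order at most $a_i$. The injectivity of \eqref{eq:petri} gives $w_i=0$ for all $i$.
\end{proof}

\subsection{The limit of the Brill--Noether variety}
Let $(C',p,q)\in\mc{U}$. On the base of the versal deformation of $C_0$, choose coordinates $(t,b)$ such that $t$ smooths the node.
Let $\ov{\mc{J}}$ be the relative compactified Picard scheme of degree $d$. We recall its structure from \cite{OS,AK,CKV}.
It is projective over the base. It carries a universal sheaf, which we trivialize along a section of the family of curves that avoids the node.
It is smooth over the base at line bundles. The remaining sheaves on $C_0$ are the $\nu_*L'$ with $L'\in J'$.
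Near these, the projection to the base has the form
\begin{equation}\label{eq:local}
(x,y,z,b)\longmapsto(xy,b),\qquad z=(z_1,z_2,\dots).
\end{equation}
The normalization of the fiber $\ov J_0$ over $C_0$ is the space of pairs $(L,\eta)$, where $L\in\Pic^d(C')$ and $\eta$ is a line in $(L_p\oplus L_q)^\vee$.
The corresponding sheaf is $\ker(\nu_*L\to\eta^\vee)$. The two branches of $\ov J_0$ along $J'$ correspond to $\eta=L_p^\vee$ and $\eta=L_q^\vee$.

The construction in Notation \ref{note} applies to this family. It gives a projective family $\mc{G}\subset\Gr(m,E)$ with a bundle $\mc{V}$.
Denote by $G_0$ the fiber over $C_0$. The preimage of $J'$ in $G_0$ is $G'$.

\begin{prop}\label{prop:local}
The family $\mc{G}$ is smooth over the base along $G_0\setminus G'$. Along $G'$ it has the local form \eqref{eq:local}, with the same functions $x$ and $y$.
In particular, smooth curves close to $C_0$ lie in $\mc{M}_g^\circ$.
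\end{prop}

\begin{proof}
At a point of $G_0\setminus G'$, the section $\sigma|_{\mc{V}}$ is transversal on the fiber, by Lemma \ref{lem:petri}(2).
Near a point of $G'$, the bundle $\Gr(m,E)$ has the form \eqref{eq:local}, with more coordinates $z$.
Since $\nu_*L'$ and $L'$ have the same cohomology, the restriction of $\sigma|_{\mc{V}}$ to $\{x=y=0,\ b=0\}$ is the section that defines $G'$.
It is transversal by Lemma \ref{lem:petri}(1). So the $mf$ local equations of $\mc{G}$ can be taken as part of the coordinates $z$, which gives the stated form.
\end{proof}

\subsection{The vanishing cycle map}
Fix $b=0$, and let $C$ be the fiber over a small $t\ne0$. Denote by $T$ the monodromy on $H^*(G)$ around $t=0$.
By Proposition \ref{prop:local}, the vanishing cycle complex is a local system of rank one on $G'$, placed in degree one.
It is constant, because the two branches are labelled by $p$ and $q$. We obtain an exact sequence
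\begin{equation}\label{eq:van}
H^k(G_0)\xrightarrow{\mathrm{sp}}H^k(G)\xrightarrow{\ \lambda\ }H^{k-1}(G')(-1)\xrightarrow{\ \delta\ }H^{k+1}(G_0).
\end{equation}
These are morphisms of mixed Hodge structures when $H^k(G)$ is given the limit mixed Hodge structure \cite[Chapter 11]{PS}.
The map $\lambda$ is linear over $H^*(G_0)$. Classes in the image of $\mathrm{sp}$ are invariant, so
\begin{equation}\label{eq:ker}
\ker\lambda\subset\ker(T-1).
\end{equation}

\begin{prop}\label{prop:taut}
We have $\lambda(R^*)=R'^*$.
\end{prop}

\begin{proof}
The family $\ov{\mc{J}}$ gives an analogous map $\lambda_J:H^k(J)\to H^{k-1}(J')$, which also satisfies \eqref{eq:ker}.
The monodromy on $H^1(J)$ is a transvection. Hence $T-1$ has rank $\binom{2g-2}{k-1}$ on $H^k(J)=\wedge^kH^1(J)$.
This number is $\dim H^{k-1}(J')$, so $\lambda_J$ is onto.

By Proposition \ref{prop:local}, the vanishing cycle complex of $\mc{G}$ is the pull-back of that of $\ov{\mc{J}}$.
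Therefore $\lambda\circ u^*=u'^*\circ\lambda_J$.
The classes $c_i(\mc{V}^\vee)$ on $G_0$ specialize to the classes $c_i$ on $G$, and they restrict to the corresponding classes $c_i'$ on $G'$.
For $w\in H^*(J)$ and a polynomial $h$, we conclude that
\[\lambda\big(u^*w\cdot h(c_1,\dots,c_m)\big)=u'^*\lambda_J(w)\cdot h(c'_1,\dots,c'_m).\]
The classes on the right span $R'^*$.
\end{proof}

The next result is not used in \S\ref{sec6}. It shows that Theorem \ref{th:intro1} never follows from the Lefschetz theorem alone.

\begin{prop}\label{prop:nonzero}
The map $\lambda$ induces a surjection $H^*(G)/R^*\to H^*(G')/R'^*$. Consequently, $P\ne0$.
\end{prop}

\begin{proof}
If $\rho=0$, then $G'$ is empty and the number of points of $G$ is the number of standard tableaux on an $m\times s$ rectangle. This is at least $2$, so $P\neq0$.
By induction and Proposition \ref{prop:taut}, it suffices to show that $\delta(P')=0$ when $\rho\ge1$.

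Let $Y$ be the normalization of $G_0$. It consists of the triples $(L,\eta,V)$ such that $V\subset H^0(L)$ is killed by $\eta$.
Let $E,F$ now denote the bundles of Notation \ref{note} on $\Pic^d(C')$, so that $f+1\ge e$.
Then $Y$ is the zero locus of a section of $\Hom(\mc{V},F\oplus\eta^\vee)$ on a $\mb{P}^1$-bundle $\widetilde{\mb{G}}$ over $\Gr(m,E)$.
Repeat the proof of Proposition \ref{prop:lef}, with $\mc{A}$ defined by the ample bundle $\Hom(E,F\oplus\mc{L}_p\oplus\mc{L}_q)$
and with $\varphi=(\varphi_1,\varphi_2)\in V\otimes(F^\vee\oplus\eta)$.
The only new fibers occur where $\varphi_2=0$. On the rank $k$ locus, this condition raises the fiber dimension by $1$ and the codimension by $k\ge1$.
So the map is still semismall, and $H^{\rho-1}(\widetilde{\mb{G}})\to H^{\rho-1}(Y)$ is onto.

Let $i_p,i_q:G'\to Y$ be the two inclusions. By the previous paragraph, $i_p^*$ and $i_q^*$ send $H^{\rho-1}(Y)$ into $R'^*$.
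Dually, $i_{p*}$ and $i_{q*}$ vanish on $P'$. The composition of $\delta$ with the pull-back to $Y$ is $\pm(i_{p*}-i_{q*})$.
Hence $\delta(P')$ lies in the kernel of $H^{\rho+1}(G_0)\to H^{\rho+1}(Y)$, which has weights at most $\rho$.
But $P'(-1)$ is pure of weight $\rho+1$, so $\delta(P')=0$.
\end{proof}

\section{Unramified classes and the Tate conjecture}\label{sec6}

\subsection{Classes unramified along the Gieseker--Petri divisor}
We first compare the monodromy in genus $g$ with the monodromy in genus $g-1$.

\begin{lem}\label{lem:desc}
Suppose that $\rho\ge1$. Then $\lambda$ maps $H^*(G)^{N_g}$ into $H^*(G')^{N_{g-1}}$.
\end{lem}

\begin{proof}
Let $\mc{T}\to\mc{M}_{g-1,2}$ be the circle bundle of $T_pC'\otimes T_qC'$, which parameterizes the directions in which the node can be smoothed.
Smoothing the node defines a map $\mc{T}\to\mc{M}_g$, up to homotopy.
By Proposition \ref{prop:local}, its restriction to $\mc{T}|_{\mc{U}}$ can be taken to land in $\mc{M}_g^\circ$. We get a commutative square
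\[\begin{array}{ccc}
\pi_1(\mc{T}|_{\mc{U}})&\longrightarrow&\Pi_g\\
\downarrow&&\downarrow\\
\pi_1(\mc{T})&\longrightarrow&\Mod_g.
\end{array}\]
Forgetting $p$ and $q$ gives a surjection $\pi_1(\mc{T}|_{\mc{U}})\to\Pi_{g-1}$.
The local form in Proposition \ref{prop:local} holds with the parameters $b$, so $\lambda$ is a morphism of local systems on $\mc{T}|_{\mc{U}}$.
Since $N_g$ is normal in $\Pi_g$, the subspace $\lambda(H^*(G)^{N_g})$ is stable under $\Pi_{g-1}$.

Let $\Delta$ be a divisorial component of $\mc{M}_{g-1}\setminus\mc{M}^\circ_{g-1}$.
Choose a small disc in $\mc{M}_{g-1,2}$ that is transversal to the preimage of $\Delta$ at a general point, and lift it to $\mc{T}$.
Its boundary $\gamma$ is a loop in $\mc{T}|_{\mc{U}}$ that is trivial in $\pi_1(\mc{T})$.
So the image of $\gamma$ in $\Pi_g$ lies in $N_g$, and $\gamma$ acts trivially on $\lambda(H^*(G)^{N_g})$.
The forgetful map is smooth, so the image of $\gamma$ in $\Pi_{g-1}$ is a small loop around $\Delta$.
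Such loops normally generate $N_{g-1}$, and the lemma follows.
\end{proof}

\begin{thm}\label{th:main}
We have $H^*(G)^{N_g}=R^*$.
\end{thm}

\begin{proof}
The local system $H^*(J)$ extends over $\mc{M}_g$ and the $c_i$ are invariant, so $N_g$ fixes $R^*$ pointwise.
By Corollary \ref{cor:split}, it remains to show that $P^{N_g}=0$. We argue by induction on $\rho$, with $m$ and $s$ fixed.

Take $C$ close to a nodal curve $C_0$, as in \S\ref{sec5}, and let $\xi\in P^{N_g}$. Then $\lambda(\xi)\in R'^*$.
For $\rho=0$ this is because $G'$ is empty. For $\rho\ge1$ it follows from Lemma \ref{lem:desc} and the induction hypothesis.
By Proposition \ref{prop:taut}, there is $\xi_0\in R^*$ with $\lambda(\xi-\xi_0)=0$. By \eqref{eq:ker}, $T$ fixes $\xi-\xi_0$.
The decomposition $R^*\oplus P$ is $T$-stable, so $T$ fixes $\xi$.

The group $\Pi_g/N_g=\Mod_g$ acts on $P^{N_g}$, and we have shown that the Dehn twist about a non-separating curve acts trivially.
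The conjugates of this twist generate $\Mod_g$. Hence every class in $P^{N_g}$ is $\Pi_g$-invariant, and $P^{N_g}=0$ by Theorem \ref{th:k3}.
\end{proof}

\begin{rem}
Dually, $P$ is spanned by the classes $\gamma\xi-\xi$ with $\gamma\in N_g$ and $\xi\in H^*(G)$.
Together with Proposition \ref{prop:nonzero}, this shows that $N_g\ne1$.
We recover the theorem of Farkas \cite{Fa} that the Gieseker--Petri locus of type $(g,r,d)$ has a divisorial component.
\end{rem}

\begin{cor}\label{cor:inv}
Let $\Gamma\subset\Pi_g$ be the preimage of a subgroup of finite index in $\Mod_g$, and let $n\ge0$.
The ring $H^*(G\times C^n)^\Gamma$ is generated by $\theta,c_1,\dots,c_m$, the point classes of the factors $C$, the diagonals,
and the $n$ pull-backs of $c_1(\mc{L})$. In particular, it consists of algebraic classes, and $H^*(G)^\Gamma\cong A/I_\rho$.
\end{cor}

\begin{proof}
The subgroup $N_g\subset\Gamma$ acts trivially on $H^*(C^n)$. By Theorem \ref{th:main}, a $\Gamma$-invariant class lies in $R^*\otimes H^*(C^n)$.
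This algebra is a quotient of $\wedge^*H^1(J\times C^n)\otimes\mb{Q}[c_1,\dots,c_m]$, where $H^1(J\times C^n)\cong H^1(C)^{\oplus(n+1)}$.
On the latter algebra, $\Gamma$ acts through a Zariski dense subgroup of $\mathrm{Sp}_{2g}$. By complete reducibility, invariant classes lift to invariant classes.
By the first fundamental theorem for the symplectic group, the invariants of $\wedge^*(H^1(C)^{\oplus(n+1)})$ are generated by the contractions of pairs of summands.
Their images are linear combinations of the divisor classes in the statement. The last assertion follows from Theorem \ref{th:rel}.
\end{proof}

\subsection{The Tate conjecture}
Since $g\ge4$, there is a dense open subscheme $U\subset\mc{M}^\circ_{g,\mb{Q}}$.
It carries a universal curve and a smooth, projective family of the varieties $G^r_d(C)$.

\begin{thm}\label{th:tate}
Fix a prime $\ell$.
\begin{enumerate}
\item Let $k$ be a finitely generated field of characteristic zero, and let $M\to\mc{M}_{g,k}$ be a finite \'etale cover with $M$ geometrically connected.
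Let $C$ be the generic curve over $K:=k(M)$. Then the Tate conjecture holds for $G^r_d(C)\times C^n$ over $K$, for all $n\ge0$.
\item There is a Zariski dense set of closed points $x\in U$ such that the Tate conjecture holds for $G^r_d(C_x)\times C_x^n$
over the number field $\mb{Q}(x)$, for all $n\ge0$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Embed $k$ in $\mb{C}$, and let $\Gamma\subset\Pi_g$ be the preimage of $\pi_1(M_{\mb{C}})$.
A Galois invariant class is invariant under the geometric monodromy. By the comparison theorem, it lies in $H^*(G\times C^n)^\Gamma\otimes\mb{Q}_\ell$.
By Corollary \ref{cor:inv}, it is a $\mb{Q}_\ell$-linear combination of classes of cycles defined over a finite Galois extension of $K$ on which $C$ has a point.
Averaging over the Galois group of this extension expresses it in terms of cycles defined over $K$.

(2) Consider the representation of $\pi_1^{\text{\'et}}(U)$ on $H^*(G,\mb{Q}_\ell)\oplus H^*(C,\mb{Q}_\ell)\oplus\mb{Q}_\ell(1)$.
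Its image is a compact $\ell$-adic Lie group. By Serre's form of Hilbert's irreducibility theorem \cite[\S10.6]{Se},
there is a Zariski dense set of closed points $x$ for which the absolute Galois group of $\mb{Q}(x)$ has the same image.
For such $x$, a Galois invariant class in $H^{2i}\big((G^r_d(C_x)\times C_x^n)_{\ov{\mb{Q}}},\mb{Q}_\ell(i)\big)$ is invariant under $\pi_1^{\text{\'et}}(U)$.
It is thus invariant under the geometric monodromy, and we conclude as in (1).
\end{proof}

\end{document}
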